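\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cO}{\mathcal O}\newcommand{\fU}{\mathfrak U}
\newcommand{\ee}{\mathbf e}\newcommand{\EE}{\mathbf E}
\newcommand{\trd}{\operatorname{trd}}\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[K\"othe's question over prime and $\ell$-adic fields]{K\"othe's
normality question over extensions of prime fields and of $\ell$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

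\begin{abstract}
Let $K$ be finitely generated over a purely transcendental extension of a
prime field or of $\Q_\ell$. This paper proves that all central division
locally finite-dimensional $K$-algebras are normally locally finite if and only
if the transcendence degree is finite. In infinite degree, we construct
tensor-indecomposable counterexamples over an arbitrary ground field. In finite
degree $d$ over $\Q$ or $\Q_\ell$, we bound the Brauer $p$-dimension in terms
of $p$ and $d$. The bound comes from a theorem on zeros of diagonal forms,
which also shows that finitely generated extensions of $\Q(\sqrt{-1})$ have
finite $u$-invariant.
\end{abstract}
\maketitle

\section{\bf Introduction}

An associative unital algebra $R$ over a field $K$ is \emph{locally
finite-dimensional} (abbr., LFD) if each finite subset of $R$ lies in a
finite-dimensional subalgebra. It is \emph{normally locally finite} (abbr.,
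NLF) if this subalgebra can always be chosen with centre $K$. K\"othe \cite{Ko}
asked whether central division LFD-algebras are NLF.

The question is tied to the Brauer $p$-dimension ${\rm Brd}_p(K)$. This is the
least $n\ge0$, or $\infty$, such that ${\rm ind}(\alpha)$ divides
${\rm exp}(\alpha)^n$ for all $\alpha\in{\rm Br}(K)$ of $p$-power exponent. As
in \cite{Ch}, we write $K\in\Phi_{\rm Br}$ if, for each prime $p$, the numbers
${\rm Brd}_p(K')$ are bounded as $K'$ ranges over the finite extensions of $K$.
Chipchakov \cite[Theorem~3.1]{Ch} proved the following.

\medskip\noindent
(1.1) \emph{If $K\in\Phi_{\rm Br}$, then every central division LFD-algebra
over $K$ is NLF. If it has countable dimension, it is a tensor product
$\otimes_pR_p$ over the primes $p$, where $R_p$ is a finite-dimensional central
division $K$-algebra of $p$-power degree.}

\medskip
The main theorem of \cite{Ch} answers K\"othe's question negatively for finite
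extensions of $K_0(X_i\colon i\in I)$, with $I$ infinite and $K_0$
algebraically closed. For finite $I$ the answer is affirmative. Indeed, fields
of type $C_m$ belong to $\Phi_{\rm Br}$ by Matzri's theorem \cite{Ma} (see
\cite[Sect.~5]{Ch}). The present paper obtains this dichotomy over the prime
fields and over $\Q_\ell$.

The main obstacle is a question raised in \cite[Sect.~2]{Ch}: do finitely
generated extensions of $\Q$ have finite Brauer $p$-dimensions? Matzri's
theorem does not apply to these fields. For curves over number fields,
Lieblich, Parimala and Suresh \cite{LPS} deduced period-index bounds from a
conjecture of Colliot-Th\'el\`ene on zero-cycles. They also deduced the
finiteness of the $u$-invariant in the totally imaginary case; see \cite{Su}
for unconditional results on the cohomology of such fields. For curves over
$\Q_\ell$, bounds are due to Saltman \cite{Sa} when $p\ne\ell$ (see also
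\cite{HHK}) and to Parimala and Suresh \cite{PS} when $p=\ell$. Leep \cite{Le}
determined the $u$-invariant of $\ell$-adic function fields of every dimension,
which settles the case $p=2$ for them. We know of no earlier bound valid in all
transcendence degrees over $\Q$, or over $\Q_p$ for odd $p$.

\section{\bf The main results}

Our first result frees \cite[Theorem~2.1]{Ch} from its hypothesis on the ground
field and strengthens its conclusion.

\begin{theo}\label{neg}
Let $K_0$ be any field, $K_\infty/K_0$ a purely transcendental extension of
infinite transcendence degree, $K/K_\infty$ a finitely generated extension, and
$p\ne{\rm char}(K_0)$ a prime. Then there is a central division LFD-algebra $R$
over $K$ such that:

{\rm (a)} $[R\colon K]$ is countably infinite, and every finite-dimensional
subalgebra of $R$ has $p$-power dimension;

{\rm (b)} $R$ is not a tensor product of two subalgebras different from $K$. In
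particular, $K$ is its only finite-dimensional central subalgebra.
\end{theo}

\begin{coro}\label{dich}
Let $K_0$ be an algebraic extension of a prime field or of $\Q_\ell$, and let
$K$ be finitely generated over a purely transcendental extension of $K_0$. Then
all central division LFD-algebras over $K$ are NLF if and only if
$\trd(K/K_0)<\infty$.
\end{coro}

Theorem \ref{neg} gives one implication. In positive characteristic, the other
follows from (1.1), because $K$ is then of type $C_m$ for some $m$. In
characteristic zero, it follows from (1.1) and the next theorem, which answers
the question quoted in Section 1.

\begin{theo}\label{brd}
For each prime $p$ and each $d\ge0$, there is an integer $s=s(p,d)$ such that
${\rm Brd}_p(K)\le s$ for every field $K$ of transcendence degree at most $d$
over $\Q$ or over some $\Q_\ell$. Hence these fields belong to $\Phi_{\rm Br}$.
\end{theo}

We deduce Theorem \ref{brd} from the following result, with the same $s$.

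\begin{theo}\label{diag}
Let $F$ be a field of transcendence degree at most $d$ over $\Q(\sqrt{-1})$ or
over some $\Q_\ell$. Then every form $a_1X_1^p+\dots+a_sX_s^p$ over $F$ has a
nontrivial zero in $F$. In particular, $u(F)<s(2,d)$.
\end{theo}

To prove Theorem \ref{diag}, we look for the zero among the sections of large
line bundles on a model of $F$. The equation becomes a system of forms over
$\Q$. Its size is unbounded, and the number of variables is only linear in the
number of equations. Section 3 prepares the model. Section 4 solves the system
over $\Q_\ell$, and Section 5 proves a Hasse principle for it.

The circle method is organized as in Birch \cite{Bi}, whose theorem needs
quadratically many variables in the number of equations. Linear bounds for
nonsingular or generic systems are due to Rydin Myerson \cite{RM}, but our
systems are singular. The new estimate that replaces these results is Lemma
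\ref{mean}. Theorems \ref{diag} and \ref{brd} are proved in Section 6. Theorem
\ref{neg} is proved in Section 7, independently of the rest.

In Sections 3--6 we fix $p$ and $d$, and put
\[
t=d+2,\qquad r=\binom{(p-1)t+d}{d},\qquad c=2(d+2)p^{2d+2p+2},
\]
\[
n=(r+3d+1)p^{d^2},\qquad s=ncp^{d^2}.
\]
The number $s$ increases with $d$. A zero of a polynomial map is called
\emph{nonsingular} if the differential there is surjective. Subalgebras contain
the unit. We use resolution of singularities and principalization of ideals in
characteristic zero, and Serre's vanishing theorem, without further reference.

\section{\bf Preparation for the proof of Theorem \ref{diag}}

Two divisors on a smooth variety are \emph{congruent at $x$} if their
coefficients agree modulo $p$ along all prime divisors through $x$. This is an
open condition on $x$. It is preserved by pull-back along birational morphisms
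of smooth varieties.

\begin{lemm}\label{popular}
Let $A_1,\dots,A_m$ be divisors on a smooth projective variety $X$ of dimension
$d$ in characteristic zero. After replacing $X$ by a smooth projective
modification, there is a divisor $E$ which, at each point, is congruent to
$A_i$ for at least $m/p^{d^2}$ indices $i$.
\end{lemm}

\begin{proof}
We may assume that the union of the supports has simple normal crossings. Then
the $A_i$ fall into at most $p^d$ congruence classes at each point. Call a
rational function $f\ne0$ \emph{$q$-popular at $x$} if $\dv f$ is congruent at
$x$ to $A_i$ for at least $q$ indices $i$. Call a nonzero coherent ideal $\cU$
\emph{$q$-good at $x$} if $\cU_x$ is generated by such functions. Both
conditions are open. The ideal $\cO_X$ is $m$-good at the generic point.

Suppose that $\cU$ is $q$-good outside a proper closed set $Y$, and let $\eta$
be a generic point of $Y$. Let $M_\eta$ be the ideal generated by the elements
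of $\cU_\eta$ that are $q/p^d$-popular at $\eta$. We claim that
$M_\eta\cO_x=\cU_x$ for every proper generization $x$ of $\eta$.

Let $f\in\cU_x$ be $q$-popular at $x$. Among the corresponding divisors, at
least $q/p^d$ are congruent to one another at $\eta$; let $A_i$ be one of them.
Write $\dv f-A_i=pC+C'$, where $C'$ avoids $x$. Let $g$ be a local equation of
$C'$ at $\eta$, so that $g$ is a unit at $x$. Choose $h\in\cO_\eta$, a unit at
$x$, with $hf/g\in\cU_\eta$. Then $h^pf/g\in M_\eta$, which proves the claim.

Thus $\cU_\eta/M_\eta$ has finite length. Consider the sections of $\cU$ whose
germs lie in $M_\eta$ at all generic points $\eta$ of $Y$. They form a coherent
ideal, which equals $\cU$ outside $Y$ and has stalk $M_\eta$ at $\eta$. It is
$q/p^d$-good outside a closed set of smaller dimension than $Y$.

After $d$ steps we have an ideal that is $m/p^{d^2}$-good everywhere. Pass to a
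smooth modification on which it becomes $\cO(-E)$. At each point, one of the
popular generators is a local equation of $E$.
\end{proof}

Divide $\{1,\dots,s\}$ into \emph{blocks} $I_1,\dots,I_n$ of size $cp^{d^2}$.

\begin{lemm}\label{model}
Let $F$ be finitely generated of transcendence degree $d$ over a field $K_0$ of
characteristic zero, and let $a_1,\dots,a_s\in F^*$. There are a smooth
projective model $X$ of $F/K_0$, invertible subsheaves $L,L_i$ of the constant
sheaf $F$, and effective divisors $\Delta_j,D_i$, such that:

{\rm (a)} $a_iL_i^p=L(-\Delta_j-D_i)$ for $i\in I_j$;

{\rm (b)} for each $j$, every point of $X$ lies outside $D_i$ for at least $c$
indices $i\in I_j$;

{\rm (c)} every point of $X$ lies outside $\Delta_j$ for at least $r+3d+1$
indices $j$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{popular} to the divisors $\dv a_i$, $i\in I_j$, to get $E_j$.
Apply it again to $E_1,\dots,E_n$ to get $E$, and pull everything back to the
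last model. Let $D_i$ and $\Delta_j$ have coefficients in $\{0,\dots,p-1\}$ and
be congruent modulo $p$ to $\dv a_i-E_j$ and $E_j-E$, respectively. Write
$\dv a_i=E+\Delta_j+D_i+pC_i$, and put $L=\cO(-E)$, $L_i=\cO(C_i)$.
\end{proof}

Fix a very ample invertible subsheaf $H$ of $F$. We shall study the maps
\begin{equation}\label{system}
\Phi_N\colon V_N=\bigoplus_iH^0(L_i\otimes H^N)\to U_N=H^0(L\otimes H^{pN}),
\quad (x_i)\mapsto\sum_ia_ix_i^p .
\end{equation}
A nonzero zero of $\Phi_N$ over $K_0$ is a nontrivial zero of our form in $F$.
A nonsingular zero is necessarily nonzero.

The next lemma serves to produce nonsingular zeros. The forms of degree
$(p-1)t$ in $d+1$ variables over $\Q$ make up a space of dimension $r$, which
is spanned by $(p-1)$-th powers. By a general choice, we obtain integral forms
$\gamma_1,\dots,\gamma_n$ of degree $t$ such that any $r$ of the
$\gamma_j^{p-1}$ are a basis of this space. Fix an integer $\delta\ne0$ such
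that $\delta$ times any monomial has integral coordinates in all these bases.

\begin{lemm}\label{onto}
Let $\cX$ be projective over $O=\Q$ or $\Z_\ell$. Let $\cH$ be an ample
invertible sheaf with sections $y_0,\dots,y_d$ having no common zero, and
denote twists by $\cH^m$ by $(m)$. Let $\cN,\cJ_1,\dots,\cJ_n$ be coherent
subsheaves of a coherent sheaf. Suppose that, at each point, at least $r$ of
the stalks of the $\cJ_j$ contain the stalk of $\cN$. Then, for all large $m$,
the sections $g_j=\gamma_j(y_0^m,\dots,y_d^m)$ satisfy
\[
\sum_jg_j^{p-1}H^0(\cJ_j(tm))\supseteq\delta H^0(\cN(ptm)).
\]
\end{lemm}

\begin{proof}
The sheaves $\cN_J=\cN\cap\bigcap_{j\in J}\cJ_j$, $|J|=r$, have sum $\cN$. The
$y_k$ define a finite morphism to $\mathbb P^d_O$. Hence there is an $m_0$ such
that, for $m\ge m_0$, the module $H^0(\cN(ptm))$ is spanned by products
$\mu f$, where $f\in H^0(\cN_J(m_0))$ for some $J$, and
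$\mu=\prod y_k^{e_k}$ has degree $ptm-m_0$. We have
\[
\sum_k\lfloor e_k/m\rfloor>pt-1-(d+1)=(p-1)t .
\]
So $\mu$ is divisible by a monomial of degree $(p-1)t$ in the $y_k^m$. Multiplied
by $\delta$, this monomial is an integral combination of the $g_j^{p-1}$,
$j\in J$. The remaining factor of $\mu f$ lies in $H^0(\cN_J(tm))$.
\end{proof}

\section{\bf Nonsingular zeros over $\ell$-adic fields}

We first treat one valuation. The case $\ell=p$ combines the Tsen--Lang count
with Schanuel's extension of Chevalley's theorem to prime powers \cite{Sch}; we
include the short argument.

\begin{lemm}\label{val}
Let $F$ be finitely generated over $\Q_\ell$, of transcendence degree at most
$d$, with an absolute value extending the $\ell$-adic one. Then every diagonal
form of degree $p$ in $c$ variables over $F$ has a nontrivial zero in the
completion of $F$.
\end{lemm}

\begin{proof}
We may assume that the coefficients are nonzero. By Abhyankar's inequality, the
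value group has rational rank at most $d+1$, so it has at most $p^{d+1}$
classes modulo $p$. After scaling and passing to a subform, we have
$c'>2p^{d+2p+1}$ coefficients $a_i$, all of absolute value $1$. The residue
field has transcendence degree at most $d$ over $\mathbb F_\ell$, so it is of
type $C_{d+1}$. If $\ell\ne p$, Hensel's lemma finishes the proof.

Let $\ell=p$. Let $W_N$ be the $\Q_p$-span of the monomials of degree at most
$N$ in the $a_i$, and let $\Lambda_N$ be its unit ball, which is a lattice. The
function $\dim W_N$ is eventually a polynomial of degree at most $d$. Hence we
can choose $N$ with $w=\dim W_{pN+1}\le2p^d\dim W_N$.

In lattice bases, the map $\Lambda_N^{c'}\to\Lambda_{pN+1}$,
$x\mapsto\sum a_ix_i^p$, is given by forms $f_1,\dots,f_w$ of degree $p$ over
$\Z_p$ in $\nu>p^{2p+1}w$ variables. The polynomial
\[
P=\prod_{k=1}^w\prod_{j=0}^{2p-1}\Bigl(1-\binom{f_k}{p^j}^{p-1}\Bigr)
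\]
has degree less than $\nu$. So its alternating sum over $\{0,1\}^\nu$ vanishes.
By Lucas' theorem, $P$ is congruent modulo $p$ to the indicator function of the
solutions of $f_1\equiv\dots\equiv f_w\equiv0\pmod{p^{2p}}$. Therefore the
origin is not the only solution in $\{0,1\}^\nu$.

We obtain $x$ with $|\sum a_ix_i^p|\le|p|^{2p}$ and $|x_i|>|p|$ for some $i$.
Since $|pa_ix_i^{p-1}|>|p|^p$, Hensel's lemma in the variable $x_i$ gives a
nontrivial zero.
\end{proof}

\begin{prop}\label{local}
In the setting of Lemma \ref{model}, let $K_0=\Q$ or $\Q_\ell$. Then there is
an integer $q\ge1$ such that $\Phi_N$ has a nonsingular zero over $\Q_\ell$ for
all large multiples $N$ of $q$.
\end{prop}

\begin{proof}
Extend scalars to $\Q_\ell$, and let $X^{\rm an}$ be the Berkovich space of
$X$. It is compact. By \cite[Theorem~1.1]{HLP}, it is homeomorphic to a subspace
of $\R^{2d+1}$.

A \emph{model} will mean a normal, flat, projective $\Z_\ell$-scheme $\cX$ with
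generic fibre $X$. It has a special fibre $\cX_0$ of dimension $d$ and a
surjective reduction map $\rho\colon X^{\rm an}\to\cX_0$. An invertible sheaf
on $\cX$ defines a continuous norm on its generic fibre. We need three standard
facts (see \cite{Ber,BL}).

(i) Every invertible sheaf on $X$ extends to some model. Finitely many models
are dominated by one carrying an ample invertible sheaf that extends a positive
power of $H$. (Close up $X$ in the embedding given by $H$. The normalized
blow-ups of this closure with centre in the special fibre are cofinal.)

(ii) Let $C\subseteq\Omega\subseteq X^{\rm an}$, with $C$ compact and $\Omega$
open. Then on some model, and hence on all models dominating it, there is an
open $\fU\subseteq\cX_0$ with $C\subseteq\rho^{-1}(\fU)\subseteq\Omega$.

(iii) A rational section of an invertible sheaf on $\cX$ that is regular and of
norm at most $1$ on $\rho^{-1}(\fU)$ is regular at every point of $\fU$. (It has
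no polar divisor meeting $\fU$, and $\cX$ is normal.)

\smallskip\noindent
\emph{Step 1.} Extend $L,L_i$ to invertible sheaves $\cL,\cL_i$ on a model, in
such a way that the $a_i$ extend to maps $\cL_i^p\to\cL$. By Lemma \ref{model}
and compactness, there is an integer $b\ge1$ with the following property. At
each point of $X^{\rm an}$, at least $r+3d+1$ blocks contain $c$ indices $i$
with $|pa_i|\ge|\ell|^{b-2p}$. Put $A=2(b+v_\ell(\delta))+1$.

Call a subset of $X^{\rm an}$ \emph{good for $j$} if there are rational
sections $x_i$ of $L_i$, $i\in I_j$, regular on it, such that throughout the
subset
\[
|x_i|<1\ (i\in I_j),\qquad \Bigl|\sum_{i\in I_j}a_ix_i^p\Bigr|<|\ell|^A,\qquad
|pa_{i_0}x_{i_0}^{p-1}|>|\ell|^b,
\]
for one fixed $i_0\in I_j$. Every point has a neighbourhood that is good for at
least $r+3d+1$ indices $j$. Indeed, Lemma \ref{val} gives a zero over the
completed residue field of the point, supported on the $c$ indices above. Scale
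it so that $|\ell|^2<\max|x_i|\le|\ell|$, and approximate it by local sections.

\smallskip\noindent
\emph{Step 2.} We use shifted grids, as in Ostrand's covering argument
\cite{Os}. By compactness, there is a $\lambda>0$ such that every ball of radius
$\lambda$ in $X^{\rm an}$, for the maximum norm of $\R^{2d+1}$, is good for
$r+3d+1$ indices.

For $1\le j\le n$, consider the open cubes of side $\lambda$ with vertices in
$(\lambda(\Z+j/n))^{2d+1}$. The \emph{core} of a cube consists of its points at
distance at least $\lambda/3n$ from its boundary. Each coordinate of a point is
closer than $\lambda/3n$ to $\lambda(\Z+j/n)$ for at most one $j$. So a point
lies in a core for all but at most $2d+1$ indices $j$.

From the $j$-th grid, keep the cubes whose trace on $X^{\rm an}$ is nonempty and
good for $j$. Each point of $X^{\rm an}$ then lies in the core of a kept cube
for at least $r+d$ indices $j$.

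Apply (ii) to the finitely many kept cubes and their cores. Take a common model
$\cX$, dominating that of Step 1, with an ample sheaf $\cH$ as in (i). For
fixed $j$, the resulting open subsets of $\cX_0$ are pairwise disjoint. Denote
their union by $\fU_j$. Each point of $\cX_0$ lies in at least $r+d$ of the
$\fU_j$.

Put $\cV_j=\bigoplus_{i\in I_j}\cL_i$. By (iii), on the open subscheme $\fU_j$
of $\cX\otimes\Z/\ell^A$ there is a section $x^{(j)}$ of $\cV_j$ which is a
zero of $\phi_j=\sum_{i\in I_j}a_iX_i^p$. Also by (iii), the differential
$\cV_j\to\cL$ of $\phi_j$ at $x^{(j)}$ has image containing $\ell^b\cL$ there.

\smallskip\noindent
\emph{Step 3.} Replacing $\cH$ by a power, we may assume that it has $d+1$
sections without common zero. By prime avoidance, choose successively sections
$h_1,\dots,h_n$ of positive powers of $\cH$ as follows. The section $h_j$
vanishes on $\cX_0\setminus\fU_j$. It is nonzero at every generic point, lying
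in $\fU_j$, of each of the sets
\[
\cX_0\cap\{h_{j'}=0\colon j'\in J\},\qquad J\subseteq\{1,\dots,j-1\}.
\]
For a point $y\in\cX_0$, at most $d$ indices $j$ satisfy both $y\in\fU_j$ and
$h_j(y)=0$, since each of them lowers the dimension of the components through
$y$. Hence at least $r$ of the $h_j$ are nonzero at $y$. Taking powers, we may
assume that all $h_j$ have the same degree, divisible by $t$.

For large $M$, the section $h_j^Mx^{(j)}$ extends from the locus $h_j\ne0$ to
all of $\cX\otimes\Z/\ell^A$. After increasing $M$, the extension is a zero of
$\phi_j$ and lifts to some $\tilde x^{(j)}\in H^0(\cX,\cV_j(m_1))$. Here $m_1$
is a multiple of $t$ independent of $j$.

Let $\cJ_j\subseteq\cL(pm_1)$ be the image of the differential of $\phi_j$ at
$\tilde x^{(j)}$. Since $A>b$, Nakayama's lemma shows that $\cJ_j$ contains
$\cN=\ell^b\cL(pm_1)$ at the points of $\cX_0$ where $h_j\ne0$. Every point of
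$\cX$ specializes to a point of $\cX_0$, so Lemma \ref{onto} applies.

\smallskip\noindent
\emph{Step 4.} Let $m$ be large, take $g_j$ from Lemma \ref{onto}, and put
\[
x=(g_j\tilde x^{(j)})_j\in\Lambda=\bigoplus_jH^0(\cV_j(m_1+tm)),\qquad
\Lambda'=H^0(\cL(pm_1+ptm)).
\]
The map $\Phi=\sum\phi_j\colon\Lambda\to\Lambda'$ has coefficients in
$\Z_\ell$, and $\Phi(x)\in\ell^A\Lambda'$. By Serre vanishing and Lemma
\ref{onto},
\[
d\Phi_x(\Lambda)=\sum_jg_j^{p-1}H^0(\cJ_j(tm))\supseteq\ell^b\delta\Lambda'.
\]
By the choice of $A$, Hensel's lemma gives a zero of $\Phi$ that is nonsingular
over $\Q_\ell$. If $\cH$ extends $H^{q_0}$, this is a zero of $\Phi_N$ with
$N=q_0(m_1+tm)$. Thus $q=q_0t$ has the required property.
\end{proof}

\section{\bf A mean value estimate and the Hasse principle}

Write $\ee(x)=e^{2\pi ix}$, and let $\EE$ denote expectation. In this section
$B$ is a large integer and $\varepsilon>0$ is arbitrary. Implied constants may
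depend on $\varepsilon$ and on all the fixed data, but not on $B$. The essential
point is that the exponent $C=p^{2d+2}$ below is independent of $M$.

Let $S_M$ be the group of integral forms of degree $M$ in $2d+2$ variables. Let
$h_1,\dots,h_p\in S_M$ be random forms with independent coefficients. Each
coefficient is distributed as the difference of two independent uniform
elements of $\{1,\dots,B\}$. For $\beta\in{\rm Hom}(S_{pM},\R/\Z)$, put
\[
G(\beta)=\EE\,\ee(\beta(h_1\cdots h_p)).
\]

\begin{lemm}\label{mean}
{\rm (a)} $B^{-O(1)}\le G(\beta)\le1$.

{\rm (b)} Let $Q$ be an integer with $2B^p<Q\le4B^p$. As $\beta$ runs over any
coset of the $Q$-torsion subgroup, we have $\sum G(\beta)^C\ll B^\varepsilon$.

{\rm (c)} Fix $0<\theta<1$. If $B$ is large and $G(\beta)\ge B^{-\theta/2}$,
then for each monomial $\mu\in S_{pM}$ there is an integer $1\le q\le B^\theta$
with $\|q\beta(\mu)\|\le B^{\theta-p}$.
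\end{lemm}

\begin{proof}
For sets $A_1,\dots,A_p$ of monomials of degree $M$, define
$G(\beta;A_1,\dots,A_p)$ in the same way, with $h_l$ supported on $A_l$. We use
the positivity of multilinear averages (compare \cite{Lo}). The distribution of
a coefficient has nonnegative Fourier transform. So, for fixed $f,g$, the
average of $\ee(\beta((h_l+f)g))$ over $h_l$ has modulus equal to the average of
$\ee(\beta(h_lg))$. Removing the shifts one at a time gives
\begin{equation}\label{shift}
\Bigl|\EE\,\ee\Bigl(\beta\Bigl(\prod_l(h_l+f_l)\Bigr)\Bigr)\Bigr|
\le G(\beta;A_1,\dots,A_p)
\end{equation}
for all fixed $f_l\in S_M$. Consequently, $G(\beta;A_1,\dots,A_p)$ does not
increase when the sets $A_l$ are enlarged. Averaging first over $h_1$ also shows
that it is at least the probability of $h_2=0$. This proves (a).

For (b), order the monomials lexicographically. A monomial of degree $pM$ is
uniquely of the form $\mu=\lambda^p\rho$, where all exponents of $\rho$ are less
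than $p$. There are at most $p^{2d+1}$ possibilities for $\rho$, since its
degree is divisible by $p$. Factor each of them, once and for all, as
$\rho_1\cdots\rho_p$ with factors of equal degree. Put $\mu_l=\lambda\rho_l$, so
that $\mu=\mu_1\cdots\mu_p$.

Let $G_\mu^+$ be the average with $A_l=\{\mu'\colon\mu'\le\mu_l\}$, and let
$G_\mu^-$ be the one with $A_l=\{\mu'\colon\mu'<\mu_l\}$. Put
$r_\mu=G_\mu^+/G_\mu^-\in(0,1]$. If $\mu<\tilde\mu$ have the same $\rho$, then
$\mu_l<\tilde\mu_l$ for all $l$, and so $G_{\tilde\mu}^-\le G_\mu^+$. Thus the
product of the $r_\mu$ with a given $\rho$ telescopes, and is at least $G$.
Hence
\begin{equation}\label{tele}
G(\beta)^C\le\prod_\mu r_\mu(\beta)^p .
\end{equation}

The ratio $r_\mu$ depends only on the coordinates $\beta(\mu')$ with
$\mu'\le\mu$. Fix those with $\mu'<\mu$, and let $\omega=\beta(\mu)$ vary. Then
$G_\mu^-$ is constant. In $G_\mu^+$, the variable $\omega$ occurs only in the
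term $\omega u_1\cdots u_p$, where $u_l$ is the coefficient of $\mu_l$ in $h_l$.
Conditioning on the $u_l$ and using \eqref{shift}, we get
\[
r_\mu=\sum_{|j|<B^p}c_j\ee(j\omega),\qquad |c_j|\le\Pr(u_1\cdots u_p=j).
\]
Here $|c_0|\le p/B$. The divisor bound gives $|c_j|\ll B^{\varepsilon-p}$ for
$j\ne0$, whence $\sum_{j\ne0}|c_j|^2\ll B^{\varepsilon-p}$. Also
$r_\mu^p\ll B^{-p}+|r_\mu-c_0|^2$. By Parseval's identity, the sum of $r_\mu^p$
over $\omega$ in any coset of $Q^{-1}\Z/\Z$ is $\ll B^\varepsilon$. Now sum
\eqref{tele} over the coordinates, starting with the largest monomial. This
proves (b).

For (c), use the sets $A_l=\{\mu_l\}$. With $\omega=\beta(\mu)$, monotonicity
and the divisor bound give
\[
G(\beta)\le\EE\,\ee(\omega u_1\cdots u_p)\ll
B^{-1}+B^{\varepsilon-p}\sum_{1\le j\le B^{p-1}}\min(B,\|j\omega\|^{-1}).
\]
By Dirichlet's theorem, there are coprime $a,q$ with $1\le q\le B^{p-\theta}$
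and $|q\omega-a|\le B^{\theta-p}$. As in the proof of Weyl's inequality
\cite[Ch.~3]{Da}, the right side is $\ll B^\varepsilon(q^{-1}+B^{-1}+qB^{-p})$.
If $q>B^\theta$, this contradicts the hypothesis.
\end{proof}

\begin{prop}\label{hasse}
Let $X$ be a smooth projective variety of dimension $d$ over $\Q$, not
necessarily geometrically connected, with a very ample sheaf $H$. Let
$a_i\colon L_i^p\to L$ be finitely many nonzero maps of invertible sheaves.
Suppose that at least $c$ of them are nonzero at each point. Define $\Phi_N$ by
\eqref{system}. Then, for every sufficiently large $N$:

{\rm (a)} $\Phi_N$ has a nonsingular zero over $\Q_\ell$ for all but finitely
many $\ell$;

{\rm (b)} if $\Phi_N$ has nonsingular zeros over $\R$ and over every $\Q_\ell$,
then it has a nonzero zero over $\Q$.
\end{prop}

\begin{proof}
\emph{Step 1: coordinates.} By generic projection, embed $X$ in
$\mathbb P^{2d+1}$ by sections of $H$. This lets us evaluate elements of $S_M$
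on $X$. Choose $m_0$ and sections $w_{i0},\dots,w_{id}$ of
$L_i\otimes H^{m_0}$ without common zero, and put $M=N-m_0$. For large $N$,
Serre vanishing gives the following.
\begin{itemize}
\item $H^0(L_i\otimes H^N)$ is spanned over $\Q$ by the sets $w_{ik}S_M$.
\item $U^i=a_iH^0(L_i^p\otimes H^{pN})$ is spanned over $\Q$ by the sets
$a_iw_{ik}^pS_{pM}$.
\item $U_N$ is spanned by the subspaces $\bigcap_{i\in J}U^i$, $|J|=c$. This
holds because the products $\prod_{i\in J}a_i$ have no common zero.
\end{itemize}

Fix such an $N$, and choose a basis $u_1,\dots,u_R$ of $U_N$ in which every
vector lies in at least $c$ of the $U^i$. Substitute $x_i=\sum_kw_{ik}f_{ik}$,
and let $z\in\Z^\nu$ be the vector of coefficients of the forms
$f_{ik}\in S_M$. After scaling the basis, $\Phi_N$ becomes a map
$\Psi\colon\Z^\nu\to\Z^R$ given by integral forms of degree $p$. We may also
assume that all $a_iw_{ik}^pS_{pM}$ lie in $\bigoplus\Z u_j$. Since $z\mapsto x$
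is surjective over $\Q$, a point $z$ is a nonsingular zero of $\Psi$ exactly
when its image is a nonsingular zero of $\Phi_N$.

For $\alpha\in(\R/\Z)^R={\rm Hom}(\bigoplus\Z u_j,\R/\Z)$, put
\[
\beta_{ik}(f)=\alpha(p!\,a_iw_{ik}^pf)\quad(f\in S_{pM}),\qquad
T_i(\alpha)=\min_kG(\beta_{ik}).
\]
There is an integer $D\ge1$ such that, whenever $u_j\in U^i$, the number
$D\alpha(u_j)$ is a fixed integral combination of the coordinates of
$\beta_{i0},\dots,\beta_{id}$.

\smallskip\noindent
\emph{Step 2: two estimates.} Fix $\xi\in\R^\nu$. Let
$z=\lfloor B\xi\rfloor+z^{(1)}+\dots+z^{(p)}$, where the $z^{(l)}$ are
independent and uniform in $\{1,\dots,B\}^\nu$. Put
$S(\alpha)=\EE\,\ee(\alpha\cdot\Psi(z))$. This is a product of one average for
each $i$.

In the $i$-th average, fix every $f_{ik'}$ with $k'\ne k$. Let
$f^{(1)},\dots,f^{(p)}$ be the random summands of $f_{ik}$. The phase is
$\beta_{ik}(f^{(1)}\cdots f^{(p)})$ plus terms each of which omits some
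$f^{(l)}$. Applying the Cauchy--Schwarz inequality $p$ times, we obtain
\begin{equation}\label{weyl}
|S(\alpha)|^{2^p}\le\prod_iT_i(\alpha).
\end{equation}

Choose a prime $Q\in(2B^p,4B^p]$; for large $B$ it does not divide $D$. Fix a
coset of the $Q$-torsion subgroup of $(\R/\Z)^R$. Let $\mathcal A$ be the set of
$\alpha$ in this coset with $\delta_i<T_i(\alpha)\le2\delta_i$ for all $i$. Let
$\pi_i$ be the projection to the coordinates $j$ with $u_j\in U^i$. On the
coset, the $\beta_{ik}$ determine $\pi_i(\alpha)$. So Lemma \ref{mean} (b) gives
$|\pi_i\mathcal A|\ll B^\varepsilon\delta_i^{-C(d+1)}$.

Each coordinate occurs in at least $c$ of the projections. Shearer's inequality
\cite{CGFS} therefore gives $|\mathcal A|^c\le\prod_i|\pi_i\mathcal A|$. Since
$c\ge2^{p+1}C(d+1)$, it follows from \eqref{weyl} that
$\sum_{\alpha\in\mathcal A}|S(\alpha)|^{1/2}\ll B^\varepsilon$. By Lemma
\ref{mean} (a), the coset is covered by $(\log B)^{O(1)}$ such sets. Averaging
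over the cosets, we find
\begin{equation}\label{half}
\int_{(\R/\Z)^R}|S(\alpha)|^{1/2}\,d\alpha\ll B^{\varepsilon-pR}.
\end{equation}

Let $\mathfrak M(\theta)$ be the set of points within $B^{\theta-p}$, in the
maximum norm, of some $a/q$ with $q\le B^\theta$. There is a $\kappa\in(0,1)$
such that, for each fixed $\theta\in(0,1)$ and all large $B$,
\begin{equation}\label{minor}
|S(\alpha)|\le B^{-\kappa\theta}\qquad(\alpha\notin\mathfrak M(\theta)).
\end{equation}
Indeed, if this inequality fails, then \eqref{weyl} lets us apply Lemma
\ref{mean} (c), with exponent $2^{p+1}\kappa\theta$, to all coordinates of all
$\beta_{ik}$. Take as common denominator $D$ times the product of the resulting
integers. Their number is fixed, so $\alpha\in\mathfrak M(\theta)$ if $\kappa$
is small enough.

\smallskip\noindent
\emph{Step 3: the major arcs.} For $a$ modulo $q$ with $\gcd(a,q)=1$, and for
$\gamma\in\R^R$, put
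\[
S_{q,a}=q^{-\nu}\sum_{z\bmod q}\ee(a\cdot\Psi(z)/q),\qquad
I(\gamma)=\EE\,\ee(\gamma\cdot\Psi(\zeta)).
\]
Here $\zeta$ is $\xi$ plus the sum of $p$ independent uniform points of
$[0,1]^\nu$. Splitting into residue classes gives, for $q\le B$,
\begin{equation}\label{major}
S(a/q+\gamma B^{-p})=S_{q,a}I(\gamma)+O(q(1+|\gamma|)/B).
\end{equation}

Let $\theta=1/(4R+4)$ and $B=Y^{4R+4}$, where $Y$ is a large integer. The boxes
forming $\mathfrak M(\theta)$ are disjoint. By \eqref{half} and \eqref{major},
\[
\Bigl(\sum_{q\le Y}\sum_a|S_{q,a}|^{1/2}\Bigr)
\int_{|\gamma|\le Y}|I(\gamma)|^{1/2}d\gamma\ll Y^\varepsilon .
\]
Both factors are $\gg1$, so each is $\ll Y^\varepsilon$.

If $q=Y$, then $a/q\notin\mathfrak M(\theta/2)$. If $Y-1<|\gamma|\le Y$, then
$\gamma B^{-p}\notin\mathfrak M(\theta/2)$. Hence \eqref{minor} and
\eqref{major} give $S_{q,a}\ll q^{-\kappa/2}$ and
$I(\gamma)\ll|\gamma|^{-\kappa/2}$. Summing over dyadic ranges, we conclude that
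\[
\mathfrak S=\sum_{q,a}S_{q,a}\quad\text{and}\quad
\mathfrak J=\int_{\R^R}I(\gamma)\,d\gamma
\]
converge absolutely. By \eqref{half} and \eqref{minor}, the integral of $|S|$
outside $\mathfrak M(\theta)$ is $o(B^{-pR})$. With \eqref{major}, this yields
\begin{equation}\label{asym}
B^{pR}\Pr(\Psi(z)=0)\longrightarrow\mathfrak S\mathfrak J\qquad(Y\to\infty).
\end{equation}

\smallskip\noindent
\emph{Step 4: proof of} (b). By the Chinese remainder theorem, $\mathfrak S$ is
the absolutely convergent product of the local densities
\[
\lim_{j\to\infty}\ell^{j(R-\nu)}\#\{z\bmod\ell^j\colon\Psi(z)\equiv0\}.
\]
A nonsingular $\ell$-adic zero can be scaled to be integral, and then Hensel's
lemma shows that the density at $\ell$ is positive. Thus $\mathfrak S>0$.

Choose $\xi$ so that the centre of the cube $\xi+[0,p]^\nu$ is a nonsingular
real zero. By scaling this zero, we may assume that $\xi+[-1,p]^\nu$ misses the
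kernel of $z\mapsto x$. As $I$ is integrable, $\Psi(\zeta)$ has a continuous
density, whose value at $0$ is $\mathfrak J$. The map $\Psi$ is a submersion at
the centre of the cube, and $\zeta$ has positive density near that point. Hence
$\mathfrak J>0$. Now \eqref{asym} gives an integral zero with $x\ne0$.

\smallskip\noindent
\emph{Step 5: proof of} (a). The absolute convergence of $\mathfrak S$ implies
that, for $j=1,2$, the number of zeros of $\Psi$ modulo $\ell^j$ is
$(1+o(1))\ell^{j(\nu-R)}$ as $\ell\to\infty$.

Let $\Sigma$ be the variety of singular zeros of $\Psi$, and let $\sigma$ be its
dimension. Consider large primes $\ell$ that split completely in a field of
definition of a $\sigma$-dimensional geometric component of $\Sigma$. By the
Lang--Weil estimate and Hensel's lemma, $\gg\ell^\sigma$ classes modulo $\ell$
contain a $\Z_\ell$-point of $\Sigma$. The differential at such a point has rank
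less than $R$. So each of these classes contains at least $\ell^{\nu-R+1}$ zeros
modulo $\ell^2$. It follows that $\sigma<\nu-R$.

Therefore, for all large $\ell$, only $O(\ell^{\nu-R-1})$ zeros modulo $\ell$
are singular. A nonsingular one exists, and it lifts to $\Z_\ell$.
\end{proof}

\section{\bf Proofs of Theorems \ref{diag} and \ref{brd}}

\begin{proof}[Proof of Theorem \ref{diag}]
We may assume that all $a_i$ are nonzero and that $F$ is finitely generated.
Since $s(p,d)$ increases with $d$, we may also assume that the transcendence
degree equals $d$. Apply Lemma \ref{model}. Over $\Q_\ell$, the assertion
follows from Proposition \ref{local}. So let $K_0=\Q$ and $\sqrt{-1}\in F$.

By Lemma \ref{model} (b), Proposition \ref{hasse} applies to each block $I_j$,
with $L(-\Delta_j)$ in place of $L$. Fix a multiple $N_0$ of $t$ that is large
enough for all these applications. Take it so large that the sheaves
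$\cJ_j=L(-\Delta_j)\otimes H^{pN_0}$ are globally generated. There is a finite
set $\Pi$ of primes such that, for $\ell\notin\Pi$, the system of every block
has a nonsingular zero $x^{(j)}$ over $\Q_\ell$ at level $N_0$.

Apply Lemma \ref{onto} over $\Q$, with $\cH=H$ and $\cN=L\otimes H^{pN_0}$. This
is allowed by Lemma \ref{model} (c). Take $m$ so large that also
$H^0(\cJ_j)H^0(H^{tm})=H^0(\cJ_j(tm))$ for all $j$. These conditions on $m$ do
not involve $\ell$. For $N=N_0+tm$ and $\ell\notin\Pi$, the vector
$(g_jx^{(j)})_j$ is a zero of $\Phi_N$. The image of the differential there
contains
\[
\sum_jg_j^{p-1}H^0(\cJ_j)H^0(H^{tm})\otimes\Q_\ell=U_N\otimes\Q_\ell ,
\]
so this zero is nonsingular. Proposition \ref{local} deals with the finitely
many $\ell\in\Pi$. Hence, for all large and sufficiently divisible $N$, the map
$\Phi_N$ has a nonsingular zero over every $\Q_\ell$.

Since $\sqrt{-1}\in H^0(X,\cO_X)$, the map $\Phi_N$ is also a polynomial map of
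vector spaces over $\Q(\sqrt{-1})$. As such, it has a nonsingular zero over
$\Q_5\supset\Q(\sqrt{-1})$, and hence over $\mathbb C$. Since
$V_N\otimes_{\Q(\sqrt{-1})}\mathbb C=V_N\otimes_\Q\R$, this is a nonsingular
real zero of the map over $\Q$. By Lemma \ref{model}, at least $c$ of the maps
$a_i\colon L_i^p\to L$ are nonzero at each point. So Proposition \ref{hasse} (b)
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{brd}]
We adapt Matzri's method of shortening a sum of symbols \cite{Ma}. Let
$F=K(\sqrt{-1},\zeta_p)$, where $\zeta_p$ is a primitive $p$-th root of unity.
By the Merkurjev--Suslin theorem \cite{MS}, a class of exponent $p$ over $F$ is
a sum of symbols $(a_i,b_i)$ of degree $p$. Suppose that a shortest such sum has
at least $s$ terms. By Theorem \ref{diag}, there are
$\lambda_1,\dots,\lambda_m\in F$, with $m\le s$ and $\lambda_m\ne0$, such that
\[
\sum_{i=1}^ma_1\cdots a_{i-1}b_i\lambda_i^p=0 .
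\]
Put $z_m=\lambda_m^pb_m$ and $z_i=\lambda_i^pb_i+a_iz_{i+1}$ for $i<m$. Then
$z_m\ne0$, $z_1=0$ and $(a_m,b_m)=(a_m,z_m)$. If $z_{i+1}\ne0$, then for any
$a'\in F^*$,
\[
(a_i,b_i)+(a',z_{i+1})=(a_iz_{i+1},b_i)+(a'b_i,z_{i+1}).
\]
The first symbol on the right has the form $(a'',z_i)$ if $z_i\ne0$, and it
vanishes if $z_i=0$. For $\lambda_i=0$ this follows from antisymmetry. Otherwise
it follows from the relations $(u,w)=(-u/w,u+w)$ and $(u,-u)=0$. Descending from
$i=m-1$ to the first vanishing $z_i$, we shorten the sum, a contradiction.

The $p$-part of $[F\colon K]$ is at most $2$. Hence every class of exponent $p$
over $K$ has index dividing $p^s$. The same holds over each finite extension of
$K$. If $\alpha$ has exponent $p^e$, split $p^{e-1}\alpha$ by an extension of
degree dividing $p^s$. Induction on $e$ gives ${\rm ind}(\alpha)\mid p^{es}$.
\end{proof}

\section{\bf Proof of Theorem \ref{neg}}

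We first reduce to the case where $K/K_0$ is purely transcendental of countably
infinite degree. The field $K$ is finite over some $K_0(T)$, with $T$ infinite
and algebraically independent. Its finitely many generators over $K_0(T)$ are
algebraic over $K_0(T_0)$, for a finite $T_0\subset T$. Choose a countably
infinite $T_1\subseteq T\setminus T_0$, and adjoin the generators and
$T\setminus T_1$ to $K_0$. Then $K=K_0(T_1)$, and $T_1$ is still algebraically
independent.

\smallskip\noindent
\emph{The construction.} Write $K=K_0(X_n,Y_n\colon n\ge1)$. Every finite
abelian group is the Galois group of an extension of $K_0(X)$ regular over $K_0$
\cite[Sect.~16.3]{FJ}. Choose such an extension $E_n/K_0(X_n)$, cyclic of degree
$p^{2n}$, with generator $\sigma_n$. The compositum $E$ of the $E_n$ is Galois
over $F=K_0(X_n\colon n\ge1)$, with group $\prod_n\langle\sigma_n\rangle$.

Put $\tau_n=\sigma_n\sigma_{n+1}^p$; it has order $p^{2n+1}$. Form the skew
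Laurent polynomial ring over $E$ in commuting variables $T_n$, with
$T_ne=\tau_n(e)T_n$ for $e\in E$. Identify $Y_n$ with the central element
$T_n^{p^{2n+1}}$, and invert the nonzero elements of $F[Y_n\colon n\ge1]$.

The result is a $K$-algebra $R$ without zero divisors. It is the union of the
subalgebras $R_m$ generated by $E_1,\dots,E_m,T_1,\dots,T_m$, and
$[R_m\colon K]=\prod_{j=2}^{2m+1}p^j$. Hence $R$ is a division LFD-algebra
satisfying (a).

The product of the groups $\langle\tau_n\rangle$ is direct: restrict a relation
among $\tau_1,\dots,\tau_m$ to $E_{m+1}$, and use induction. So the centralizer
of $E$ in $R$ is $EK$. The restrictions of $\tau_1,\dots,\tau_m$ generate the
Galois group of $FE_1\cdots E_m$ over $F$. Therefore $R$ has centre $K$.

\smallskip\noindent
\emph{The commutator pairing.} By regularity, the construction commutes with
the passage from $K_0$ to its algebraic closure. So, in proving (b), we may
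assume that $K_0$ is algebraically closed.

Then $E_n$ is obtained by adjoining a $p^{2n}$-th root of a rational function
that is not a $p$-th power. Hence $E_n/K_0(X_n)$ is totally ramified at some
place. Let $\pi_n\in E_n$ be a uniformizer there. The residue of
$\sigma_n(\pi_n)/\pi_n$ is a primitive $p^{2n}$-th root of unity. Composing
these places lexicographically gives a Galois-invariant valuation of $E$. Extend
it to $R$ by taking first the lexicographically least monomial in the $T_n$, and
then the value of its coefficient.

We get a valuation $v$ of $R$ with residue field $K_0$, and
\[
W=v(R^*)/v(K^*)=\bigoplus_{j\ge2}\langle w_j\rangle,\qquad
w_{2n}=[v(\pi_n)],\quad w_{2n+1}=[v(T_n)],
\]
where $w_j$ has order $p^j$. The residue of $xyx^{-1}y^{-1}$ defines the
canonical alternating pairing $\langle\ ,\ \rangle$ on $W$ (cf. \cite{TW}). We
write its values additively. By the definition of $\tau_n$, the element
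$\langle w_j,w_{j+1}\rangle$ has order $p^j$ for every $j\ge2$.

For a subalgebra $S$, let $W_S\subseteq W$ be the image of $v(S^*)$. If $S$ is
finite-dimensional, then $|W_S|=[S\colon K]$. Indeed, this holds for $R_m$. For
$S\subseteq R_m$, it follows from the inequalities
$[W_{R_m}\colon W_S]\le[R_m\colon S]$ and $|W_S|\le[S\colon K]$.

If $S$ has centre $K$, then the pairing is nondegenerate on $W_S$. To see this,
let $b\in S^*$ have value orthogonal to $W_S$. By Wedderburn's factorization
theorem \cite[(16.9)]{Lam}, the minimal polynomial of $b$ over $K$ is a product
$\prod_{i=1}^m(X-b_i)$, where the $b_i$ are conjugates of $b$ in $S$. Each
$b_ib^{-1}$ has residue $1$. Since $m$ is a power of $p$, it is nonzero in
$K_0$. Thus the element $\sum b_i\in K$ has value $v(b)$.

\smallskip\noindent
\emph{Indecomposability.} Suppose that $R=S\otimes_KS'$, with $S,S'\ne K$. Both
factors have centre $K$. The groups $W_S$ and $W_{S'}$ are nonzero and
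orthogonal, so nondegeneracy gives $W_S\cap W_{S'}=0$. Comparing orders and
dimensions for finite-dimensional subalgebras of $S$ and $S'$, we get
$W=W_S\oplus W_{S'}$.

For an abelian $p$-group $A$, consider the Ulm quotients
\[
P_j(A)=A[p^j]/(A[p^{j-1}]+pA[p^{j+1}]),
\]
where $A[p^j]$ is the $p^j$-torsion. They commute with direct sums. We have
$P_1(W)=0$, and for $j\ge2$ the group $P_j(W)$ has order $p$ and is generated by
$w_j$. So exactly one of $P_j(W_S)$ and $P_j(W_{S'})$ is nonzero for each
$j\ge2$.

Each summand occurs for some $j$. Indeed, it contains an element of order $p$,
which has a finite height $j-1$, and a $p^{j-1}$-th part of this element in the
summand is nonzero in $P_j$. After interchanging $S$ and $S'$ if necessary,
there is therefore a $j\ge2$ with $P_j(W_S)\ne0$ and $P_{j+1}(W_{S'})\ne0$.

For every $i$, the form $p^{i-1}\langle\ ,\ \rangle$ on $W[p^i]$ factors through
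the cyclic group $P_i(W)$. Being alternating, it is zero. Applying this for
$i=j$ and $i=j+1$, we see that
\[
W[p^j]\times W[p^{j+1}]\ni(x,y)\longmapsto p^{j-1}\langle x,y\rangle
\]
factors through $P_j(W)\times P_{j+1}(W)$. It is nonzero at $(w_j,w_{j+1})$, and
hence at every pair of nonzero classes. This contradicts the orthogonality of
$W_S$ and $W_{S'}$.

Finally, a finite-dimensional central subalgebra $S\ne K$ would give a
decomposition of $R$ as the tensor product of $S$ and its centralizer. Theorem
\ref{neg} is proved. \qed

\medskip
Some questions remain. Like \cite[Theorem~2.1]{Ch}, Theorem \ref{neg} does not
cover $p={\rm char}(K)$; this does not affect Corollary \ref{dich}. The
constants $s(p,d)$ are very large, and we have made no attempt to find the best
ones. We also do not settle the question, raised at the end of \cite{Ch},
whether central division LFD-algebras of countable dimension admit primary
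decompositions over arbitrary fields. Over the fields of Theorem \ref{brd} they
do, by (1.1).

\begin{thebibliography}{CGFS}
\bibitem[Ber]{Ber} V. G. Berkovich, \emph{Spectral Theory and Analytic Geometry
over Non-Archimedean Fields}, Amer. Math. Soc., 1990.
\bibitem[Bi]{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc.
Ser. A 265 (1962).
\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, \emph{Formal and rigid geometry
I. Rigid spaces}, Math. Ann. 295 (1993).
\bibitem[Ch]{Ch} I. D. Chipchakov, \emph{On K\"othe's normality question for
locally finite-dimensional central division algebras}, arXiv:2403.14564.
\bibitem[CGFS]{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl, J. B. Shearer,
\emph{Some intersection theorems for ordered sets and graphs}, J. Combin.
Theory Ser. A 43 (1986).
\bibitem[Da]{Da} H. Davenport, \emph{Analytic Methods for Diophantine Equations
and Diophantine Inequalities}, 2nd ed., Cambridge Univ. Press, 2005.
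\bibitem[FJ]{FJ} M. D. Fried, M. Jarden, \emph{Field Arithmetic}, 3rd ed.,
Springer, 2008.
\bibitem[HHK]{HHK} D. Harbater, J. Hartmann, D. Krashen, \emph{Applications of
patching to quadratic forms and central simple algebras}, Invent. Math. 178
(2009).
\bibitem[HLP]{HLP} E. Hrushovski, F. Loeser, B. Poonen, \emph{Berkovich spaces
embed in Euclidean spaces}, Enseign. Math. 60 (2014); arXiv:1210.6485.
\bibitem[Ko]{Ko} G. K\"othe, \emph{Schiefk\"orper unendlichen Ranges \"uber dem
Zentrum}, Math. Ann. 105 (1931).
\bibitem[Lam]{Lam} T. Y. Lam, \emph{A First Course in Noncommutative Rings},
2nd ed., Springer, 2001.
\bibitem[Le]{Le} D. B. Leep, \emph{The $u$-invariant of $p$-adic function
fields}, J. Reine Angew. Math. 679 (2013).
\bibitem[LPS]{LPS} M. Lieblich, R. Parimala, V. Suresh,
\emph{Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants}, Math.
Ann. 360 (2014).
\bibitem[Lo]{Lo} S. Lovett, \emph{The analytic rank of tensors and its
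applications}, Discrete Anal. (2019).
\bibitem[Ma]{Ma} E. Matzri, \emph{Symbol length in the Brauer group of a
field}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[MS]{MS} A. S. Merkurjev, A. A. Suslin, \emph{$K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk
SSSR Ser. Mat. 46 (1982).
\bibitem[Os]{Os} P. A. Ostrand, \emph{Dimension of metric spaces and Hilbert's
problem 13}, Bull. Amer. Math. Soc. 71 (1965).
\bibitem[PS]{PS} R. Parimala, V. Suresh, \emph{Period-index and $u$-invariant
questions for function fields over complete discretely valued fields}, Invent.
Math. 197 (2014).
\bibitem[RM]{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of
forms in many variables}, Invent. Math. 213 (2018).
\bibitem[Sa]{Sa} D. J. Saltman, \emph{Division algebras over $p$-adic curves},
J. Ramanujan Math. Soc. 12 (1997).
\bibitem[Sch]{Sch} S. H. Schanuel, \emph{An extension of Chevalley's theorem to
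congruences modulo prime powers}, J. Number Theory 6 (1974).
\bibitem[Su]{Su} V. Suresh, \emph{Third Galois cohomology group of function
fields of curves over number fields}, Algebra Number Theory 14 (2020).
\bibitem[TW]{TW} J.-P. Tignol, A. R. Wadsworth, \emph{Value Functions on Simple
Algebras, and Associated Graded Rings}, Springer, 2015.
\end{thebibliography}
\end{document}
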